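# Infinitely many solutions of the Brezis–Nirenberg problem on every three-dimensional domain

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary. We study
$$-\Delta u=\lambda u+u^5\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1}$$
with energy $J(u)=\frac12\int(|\nabla u|^2-\lambda u^2)-\frac16\int u^6$. Let $\lambda_1$ and $\phi_1>0$ be the first Dirichlet eigenvalue and eigenfunction.

**Known results.**

- Positive least-energy solutions exist for $\lambda\in(\lambda_*,\lambda_1)$, where $\lambda_*>0$ is determined by the Robin function [1, 2, 7].
- Solutions exist for $\lambda$ in an interval to the left of each eigenvalue [3]. See [8] for later refinements.
- Sun, Wei and Yang [12] proved that on the **ball** there are infinitely many sign-changing solutions for every $\lambda>0$. This answered Brezis' first open problem. In [13] they treat more general domains for sufficiently **small** $\lambda$.
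- On arbitrary domains, infinitely many solutions for every $\lambda>0$ are known in dimensions at least $7$ [6].

In [12] it is asked, as the "Generalized Brezis' Open Problem", whether (1) has infinitely many solutions for every $\lambda>0$ on every strictly star-shaped domain. To my knowledge, even one nontrivial solution for every $\lambda>0$ was not known on such domains. We answer the question, with no geometric assumption.

**Theorem.** *For every smooth bounded domain $\Omega\subset\mathbb R^3$ and every $\lambda>0$, problem (1) has a sequence of sign-changing classical solutions $u_m$ with $J(u_m)\to\infty$.*

The threshold $\lambda_*$ and all eigenvalues are included. The range of $\lambda$ is optimal, by Pohozaev's identity.

**Method.** The crown solution of del Pino, Musso, Pacard and Pistoia [5] consists of one large bubble and a ring of $m$ small ones. We prove that it is quantitatively rigid as $m\to\infty$ (§3). We then replace one *small* bubble by a given approximate solution $u$ of (1). Seen from $\Omega$, this inserts a tiny cluster at a point $y$, whose energy depends on the curvature of $u^4dx^2$ at $y$ (§4). This settles $\lambda_*<\lambda\le\lambda_1$ (§5). Inserting a cluster next to a concentrated nodal bubble produces a "point charge" $a$ with self-energy $-a^{12}$ (§6). Equilibria of such charges exist for all remaining $\lambda$ (§7).

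Several ideas are borrowed. Inversion at a nodal point is from [12], the Fourier decomposition of the crown is from [10], and using the number of bubbles as a parameter is from [14]. The singular model of §3 and the Coulomb problem of §7 were suggested by doubling constructions for minimal surfaces [9, 4].

**Notation.** $J_0$ is the energy with $\lambda=0$ on $\mathbb R^3$ or, equivalently, on $S^3$. The Dirichlet norm is $\|\cdot\|$, and $U=(1+|x|^2/3)^{-1/2}$. Conformal maps act by $\gamma^*f=|\gamma'|^{1/2}f\circ\gamma$, with inverse $\gamma_*$.

Limits are taken as $m\to\infty$ in $4\mathbb N$. We write $X\preceq Y$, or $X=\tilde O(Y)$, if $|X|\le C_\tau m^\tau Y$ for every $\tau>0$. The inequality $\|f^{(j)}\|_\infty\lesssim\|f\|_\infty^{1-j/k}\|f\|_{C^k}^{j/k}$ on a fixed interval gives:

**(I)** If $f\preceq m^{-p}$ and every derivative of $f$ is $\preceq1$, then every derivative of $f$ is $\preceq m^{-p}$.

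By polarization, (I) also holds on balls of any dimension, after shrinking the ball. To *eliminate* a variable means to solve its critical point equation by the implicit function theorem.

## 2. Reduction with an unbounded number of bubbles

A finite-energy solution $Q$ of $-\Delta Q=Q^5$ is *nondegenerate* if $\ker J_0''(Q)$ is the tangent space of its Möbius orbit. The solution $U$ is nondegenerate. We allow one further fixed nondegenerate solution $Q$.

A *bubble* is a function $Q_j=\mu_j^{-1/2}q_j((\cdot-x_j)/\mu_j)$, with $q_j$ in a fixed compact part of the orbits of $\pm U,\pm Q$. Its *envelope* is $\hat U_j=\mu_j^{-1/2}U((\cdot-x_j)/\mu_j)$. Let $Z_{jk}$ be a basis of the tangent space of the orbit at $Q_j$, orthonormal in $L^2(Q_j^4dx)$.

A *configuration* consists of the following.

- Any number of bubbles, with centres in a fixed compact subset of $\Omega$. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near this set.
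- A point $z$ in a fixed compact subset of a finite-dimensional space $E_0$ spanned by eigenfunctions. Let $\Pi_0$ be the projection onto $E_0$. We are given a smooth family $u_z\in C^\infty(\bar\Omega)\cap H_0^1$ with $\Pi_0u_z=z$. We assume that $J'(u_z)=c^0+o(1)$ with $c^0\in E_0$, and that $J''(u_z)$ is uniformly nondegenerate on $E_0^\perp$. We give $u_z$ the envelope $\hat U_0=U$.

Put $\Sigma=\sum\hat U_j$ and $\mathsf X_k=\Sigma^k-\sum\hat U_j^k$. The smallness hypothesis is
$$\int_{\mathbb R^3}\mathsf X_6\to0. \tag{H}$$
Define
$$V=u_z+\chi\sum Q_j,\qquad \mathcal C(u)=\Big(\Pi_0u-z,\ \big(\textstyle\int Q_j^4Z_{jk}u\big)_{j,k}\Big),\qquad \mathcal J(u,c)=J(u)-c\cdot\mathcal C(u).$$
Multipliers carry the $\ell^2$ norm.

A one-parameter family of configurations is *tame* if all $t$-derivatives of $z,q_j,x_j,\log\mu_j$ are bounded and
$$|\partial_t^k(x_i-x_j)|\le C_k|x_i-x_j|\quad\text{for all }i,j,k.$$

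**Lemma 1.** Assume (H).

(a) In a fixed small ball about $(V,c^0)$, $\mathcal J$ has a unique critical point $(u,c)$, and it lies at distance $o(1)$. The critical value $F$ is a smooth function of the configuration.

(b) If $(\tilde V,\tilde c)=(V,c^0)+o(1)$ and $\mathsf e=\|\mathcal J'(\tilde V,\tilde c)\|$, then $\|u-\tilde V\|\lesssim\mathsf e$ and $|F-\mathcal J(\tilde V,\tilde c)|\lesssim\mathsf e^2$.

(c) At a critical point of $F$, we have $J'(u)=0$ and $\dim\ker J''(u)=\dim\ker D^2F$.

(d) Along tame families, $|\partial_t^kF|\le C_k$ for all $k\ge1$.

The same holds for $J_0$ on $\mathbb R^3$, with $\chi=1$ and without $u_z$.

*Proof.* We have $\mathsf X_k\asymp\Sigma^{k-1}(\Sigma-\max\hat U_j)$. Hence (H) gives $\|\mathsf X_5\|_{6/5}+\|\mathsf X_4\|_{3/2}\to0$. On $\Omega$,
$$|J'(V)-J'(u_z)|\lesssim\mathsf X_5,\qquad \Big|V^4-u_z^4-\sum Q_j^4\Big|\lesssim\mathsf X_4.$$
Also $|\mathcal C(V)|\lesssim\int\mathsf X_6$. So $(V,c^0)$ is almost critical.

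Define $T:H_0^1\to\bigoplus L^2$ by $T_0\phi=(\lambda+5u_z^4)^{1/2}\phi$ and $T_j\phi=\sqrt5\,Q_j^2\phi$. Then $J''(V)=I-T^*T+o(1)$. The squared Hilbert–Schmidt norm of the off-diagonal part of $TT^*$ is at most
$$C\sum_{i\ne j}\iint\frac{\hat U_i^4(x)\hat U_j^4(y)}{|x-y|^2}\lesssim\sum_{i\ne j}\int\hat U_i^4\hat U_j^2\to0 .$$
Since $\max\mu_j\to0$, the blocks $T_jT_j^*$ with $j\neq0$ are uniformly close to their whole-space versions.

The linearized constraints are equivalent to $\mathsf PT\phi$, with $\mathsf P$ a block-diagonal projection. Consider the linearized system
$$\phi-T^*T\phi-T^*c=f,\qquad \mathsf PT\phi=h,\qquad c\in\operatorname{ran}\mathsf P.$$
For $\psi=T\phi$ it reads $\psi-TT^*(\psi+c)=Tf$, $\mathsf P\psi=h$. This is an $o(1)$ perturbation of a block-diagonal system. The blocks are uniformly invertible by nondegeneracy. So $\mathcal J''$ has a uniformly bounded inverse.

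The same argument applied to the envelopes gives $\int\Sigma^4\phi^2\lesssim\|\phi\|^2$. By Hölder's inequality,
$$\int\Sigma^{6-k}|\phi|^k\lesssim\|\phi\|^k\qquad(2\le k\le6). \tag{2}$$
The implicit function theorem now gives (a) and (b).

(c) The derivative $\partial_zF$ is the $E_0$-component of $c$. The derivative in the direction $Z_{jl}$ is $-\sum_kc_{jk}\int\partial_l(Q_j^4Z_{jk})u$. Replacing $u$ by $Q_j$ changes each integral by $o(1)$. Differentiating $\int Q_j^5Z_{jk}=0$ shows that the integral then equals $-\delta_{kl}$. Hence $c=0$.

The invertibility of these matrices also shows that the sets $\{\mathcal C=0\}$ foliate a neighbourhood of $u$. Since $J''$ is nondegenerate along the leaves, the two kernels have the same dimension.

(d) Apply Whitney's linear Lipschitz extension operator [11, Ch. VI] to the data $x_j(t)-x_j(0)$ at $x_j(0)$, and $0$ outside a compact subset of $\Omega$. For small $t$ this gives bi-Lipschitz maps $\psi_t$ with $\psi_0=\mathrm{id}$ and $\psi_t(x_j(0))=x_j(t)$. Every $\partial_t^k\psi_t$ is uniformly Lipschitz. Consequently
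$$|\partial_t^k(Q_j\circ\psi_t)|+|\partial_t^k(Z_{jk}\circ\psi_t)|\lesssim\hat U_j .$$

Now $\mathcal J(V+\phi\circ\psi_t^{-1},c)$ is a polynomial in $(\phi,c)$. Change variables by $\psi_t$. The quantities $J(V)-J(u_z)-\sum J_0(Q_j)$, $J'(V)-J'(u_z)$ and $\mathcal C(V)$ consist only of mixed terms. Their $t$-derivatives are therefore controlled by $\mathsf X_6$ and $\mathsf X_5$ as above. The $t$-derivatives of the higher coefficients are bounded by (2). Differentiating the implicit equation gives (d). ∎

## 3. Uniform rigidity of the crown

### 3.1 A singular model

We work on $S^3\subset\mathbb C\times\mathbb R^2$ with chordal distance and $L=-\Delta+\frac34$. Then $L|y-x|^{-1}=4\pi\delta_x$, and the constant $v_*=(3/4)^{1/4}$ is a bubble.

Let $\theta_j=2\pi j/m$, $p_j=(e^{i\theta_j},0)$ and $d_{ij}=|p_i-p_j|$, for $j\in\mathbb Z/m$. For $P=(\alpha_j,Y_j)_j$, with $Y_j=(\eta_j,\omega_j)\in\mathbb R\times\mathbb R^2$, put
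$$a_j=a(1+\alpha_j),\qquad x_j=\big(\sqrt{1-|\omega_j|^2}\,e^{i(\theta_j+\eta_j)},\,\omega_j\big),$$
$$s^2=|P|^2=\sum_j\big(\alpha_j^2+|Y_j|^2+m^2|Y_{j+1}-Y_j|^2\big).$$
Here $a\le10/(m\log m)$, and $s\le s_0$ with $s_0$ small and fixed. We have
$$|Y_j|\lesssim m^{-1/2}s,\qquad\sum_j|Y_{j+k}-Y_j|^2\lesssim d_{0k}^2s^2. \tag{3}$$

Let $U_j=a_j(|y-x_j|^2+\mu_j^2)^{-1/2}$, with $\mu_j\asymp a^2$ chosen so that $LU_j=U_j^5$. Let $w=\sum a_j/|y-x_j|$. At any point, the terms of $w$ other than the nearest one sum to $O(1)$. So the configuration $\{-v_*,U_0,\dots,U_{m-1}\}$ satisfies (H), the integral being $O(ma)$. By (3), unit-speed lines in $P$ are tame; here we give $-v_*$ the centre $x_0$. Let $F_0(P)$ be the function of Lemma 1.

Let $B_j=B(x_j,a)$. Fix $M$ with $w\le M$ outside $\bigcup B_j$. Fix a smooth $\Theta$ with $\Theta(t)=t^6/6$ for $t\le M$ and $\Theta(t)=0$ for $t\ge2M$. Let $\Pi$ be the projection onto linear functions. We solve
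$$Lv+\Theta'(w-v)=\ell,\qquad\Pi(v-w)=0,\qquad\ell\text{ linear}. \tag{4}$$
At $w=0$, $v=v_*$, the linearization is $-\Delta-3$, whose kernel is the range of $\Pi$. Contraction in $L^\infty$ therefore gives a solution near $(v_*,0)$ for every small $w\ge0$ in $L^2$. It is Lipschitz in $w$.

The function $Lv$ is bounded, with Lipschitz constant $O(1/a)$. So $v$ is bounded in $C^{1,\beta}$ for all $\beta<1$, and $|D^2v|\lesssim m^2$.

By (3), the derivative $\dot w$ in a unit direction of $P$ is $O(m^{-1/2})$ in $L^1$. It is also $O(m^{-1/2})$ in $L^2$ of the set $\{\min|y-x_j|\gtrsim a\}$, which contains the support of $\Theta''(w-v)$. Differentiating (4) gives
$$\|v_P-v_0\|_\infty+|\ell_P|\lesssim m^{-1/2}s, \tag{5}$$
since $\ell_0=0$ by symmetry.

By the intermediate value theorem we choose $a\asymp1/(m\log m)$ with
$$v_0(p_0)=\sum_{j\ne0}a/d_{0j}. \tag{6}$$
Set $r=ma^2/2\pi$. Thus $a$, $r$ and $1/m$ agree up to logarithms. Define
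$$W=\sum U_j-v,\qquad\mathcal N=\tfrac12\|v\|^2-\int\Theta(w-v),\qquad\mathcal E(P)=\mathcal N-4\pi\sum_{i<j}\frac{a_ia_j}{|x_i-x_j|}.$$
The derivative of $\mathcal N$ with respect to $w$ is $Lv$. Hence $\partial_{a_j}\mathcal N=4\pi v(x_j)$ and $\nabla_{x_j}\mathcal N=4\pi a_j\nabla v(x_j)$. By (6) and symmetry, $D\mathcal E(0)=0$.

**Lemma 2.** Let $h_j=W-U_j$. There are $\tau_j\ge0$ with $|\tau|_{\ell^2}\lesssim s+m^{-3/2}$ such that
$$|h_j(y)|\lesssim\tau_j+m^2|y-x_j|^2\quad\text{for }|y-x_j|\le\pi/m. \tag{7}$$
Moreover
$$\|J_0'(W)+\ell\|_{H^{-1}}+|\mathcal C(W)|\preceq rs+r^{5/3}, \tag{8}$$
$$F_0=mJ_0(U)+\mathcal E+\tilde O(r^2). \tag{9}$$

*Proof.* Let $H_j=\sum_{i\ne j}a_i/|y-x_i|$. On the cap in (7), $|D^2H_j|\lesssim m^2$ and $h_j=H_j-v+O(m^{-2})$. Rotating $x_j$ to $p_j$ and using (6), we get
$$|H_j(x_j)-v_0(p_j)|+\frac{|\nabla H_j(x_j)|}m\lesssim\sum_{i\ne j}\frac a{d_{ij}}\Big(|\alpha_i|+|Y_i|+|Y_j|+\frac{|Y_i-Y_j|}{d_{ij}}\Big).$$
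By (3), the right side is $O(s)$ in $\ell^2$. Since $\nabla v_0(p_j)=0$,
$$|v_0(y)-v_0(p_j)|\lesssim\min(|y-p_j|,\,m^2|y-p_j|^2)\lesssim m^{-1/2}s+m^2|y-x_j|^2.$$
Together with (5), this proves (7).

Next, $J_0'(W)+\ell=\sum U_j^5-W^5+\Theta'(w-v)$. By (7), this is bounded by a constant times
$$\sum\tau_jU_j^4+\sum1_{B_j}\frac{a^2}{|y-x_j|^2}+\sum\Big(1+\frac{|y-x_j|}a\Big)^{-5}+\Big(w-\sum U_j\Big).$$
The first sum is $O(a|\tau|_{\ell^2})$ in $H^{-1}$, by (2) and $\int U_j^4\lesssim a^2$. The next two are $O((ma^3)^{5/6})$ in $L^{6/5}$, and the last term is $\tilde O(r^3)$ there. The constraints for $U_j$ are bounded by $C\int U_j^5|h_j|\preceq r\tau_j+r^3$. Those for $-v_*$ are $\tilde O(r^3)$ by (4). This gives (8).

Finally, $W^6/6=\Theta(W)$ off $\bigcup B_j$, while on $B_j$
$$W^6/6-\Theta(W)=U_j^6/6+U_j^5h_j+O(U_j^4h_j^2+1).$$
The errors, and the integrals of $U_j^6+U_j^5|h_j|$ outside $B_j$, sum to $\tilde O(r^2)$. Hence
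$$J_0(W)=mJ_0(U)+\mathcal N-\tfrac12\sum_{i\ne j}\int U_j^5U_i+\tilde O(r^2).$$
Also $\int U_j^5U_i=4\pi a_ia_j|x_i-x_j|^{-1}(1+\tilde O(r^2))$. Now (9) follows from (8) and Lemma 1(b). ∎

### 3.2 The Hessian

Let $\mathcal P=\{P:Y_0=0,\ \omega_{m/4}=0\}$. This is a complement of the five-dimensional space of infinitesimal rotations. By (3), the corresponding projections are uniformly bounded.

**Lemma 3.** On $\mathcal P$, $D^2\mathcal E(0)$ has an inverse of norm $\preceq1/r$.

*Proof.* The rotations lie in the kernel, so it suffices to work modulo rotations. By symmetry the Hessian splits into Fourier modes $0\le n\le m/2$, and $\omega$ decouples from $(\alpha,\eta)$. It suffices to treat sequences along which $n$ is constant or $n\to\infty$. Put $\Gamma(\theta)=1/(2|\sin(\theta/2)|)$ and $\Lambda_n=\log(m/n)$.

*The Coulomb sum in the variables $(\alpha,\eta)$.* On $\alpha_j=\alpha e^{in\theta_j}$, $\eta_j=i\eta e^{in\theta_j}$, its contribution is $-4\pi a^2m$ times the form $A_n\alpha^2+2B_n\alpha\eta+C_n\eta^2$. With sums over $j\neq0$,
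$$A_n=\sum\Gamma(\theta_j)\cos n\theta_j,\quad B_n=-\sum\Gamma'(\theta_j)\sin n\theta_j,\quad C_n=\sum\Gamma''(\theta_j)(1-\cos n\theta_j).$$
Let $T_n=\sum\Gamma(\theta_j)^3(1-\cos n\theta_j)$ and $k_l=\cot(\pi(l-\frac12)/m)$. Trigonometric identities and $\Gamma''=2\Gamma^3-\Gamma/4$ give
$$A_n-A_{n-1}=-k_n,\qquad B_n-B_{n-1}=\tfrac12(A_n+A_{n-1}),$$
$$T_{n+1}-2T_n+T_{n-1}=A_n,\qquad C_n=2T_n-\tfrac14(A_0-A_n).$$
Summing these,
$$B_n=nA_n+b_n,\qquad C_n=n^2A_n+2nb_n-c_n,$$
where $b_n=\sum_{l=1}^n(l-\frac12)k_l\asymp mn$ and $c_n=\sum_{l=1}^n(l-\frac12)^2k_l\asymp mn^2$. With $\sigma=\alpha+n\eta$, the form becomes
$$A_n\sigma^2+2b_n\sigma\eta-c_n\eta^2. \tag{10}$$

Since $A_{m/2}=-\frac m\pi\log2+O(1)$, we have $A_n=\frac m\pi(\Lambda_n+O(1))$ for $n\ge1$. We claim that $A_nc_n+b_n^2\gtrsim m^2n^2\Lambda_n$. This is clear if $n/m\to0$. If $\pi n/m\to t\in(0,\pi/2]$, then $(\pi/m)^4(A_nc_n+b_n^2)\to\mathsf A\mathsf c+\mathsf b^2$, where
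$$\mathsf A=-\log(2\sin t),\qquad\mathsf b=\int_0^tx\cot x\,dx,\qquad\mathsf c=\int_0^tx^2\cot x\,dx<t\mathsf b.$$
This limit is strictly greater than
$$\frac{\mathsf c}t(t\mathsf A+\mathsf b)=-\frac{\mathsf c}t\int_0^t\log(2\sin x)\,dx\ \ge\ 0.$$
The claim follows. So for $n\ge1$, (10) is uniformly nondegenerate relative to $N_n=m(\Lambda_n\sigma^2+n^2\eta^2)$.

*The term $\mathcal N$.* By (4), its second derivative in $w$ is
$$\mathcal B(f,f')=\int f'\big(\dot\ell-\Theta''\cdot(f-\dot v)\big),\qquad \|\dot v\|_6+|\dot\ell|\lesssim\|f\|_{6/5},$$
where $(\dot v,\dot\ell)$ is the linear response to $f$. Let $K(\theta,\theta')$ be its value on the Green functions with poles $(e^{i\theta},0)$ and $(e^{i\theta'},0)$. Writing $\Gamma=\Gamma(\theta-\theta')$,
$$|K|\lesssim1,\qquad|\partial_\theta K|\lesssim\log(2+\Gamma),\qquad|\partial_\theta\partial_{\theta'}K|\lesssim\Gamma .$$
The last bound also holds for transverse derivatives.

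The coefficient $\Theta''$ is bounded and tends to $5v_*^4$ in measure. So $K$ converges uniformly to a continuous even kernel $K_\infty(\theta-\theta')$. The above derivatives converge locally uniformly off the diagonal.

The diagonal $(\alpha_j,\eta_j)$ entries vanish by reflection. The diagonal $(\eta_j,\eta_j)$ entries are determined by rotation invariance. Hence $\mathcal N$ contributes $a^2m$ times the form with coefficients
$$\sum_jK\cos n\theta_j,\qquad-\sum_{j\ne0}\partial_\theta K\sin n\theta_j,\qquad-\sum_{j\ne0}\partial_\theta\partial_{\theta'}K\,(1-\cos n\theta_j),$$
the kernels being evaluated at $(\theta_j,0)$.

If $n\to\infty$, these are $o(m)$, $O(m)$ and $O(m\log n)$, the first by the Riemann–Lebesgue lemma. If $n$ is fixed, Riemann sums and integration by parts show that the form divided by $m$ tends to a multiple of $\sigma^2$. In both cases it is $o(N_n)$, so nondegeneracy persists. For $n=0$, $\eta$ is a rotation, and $A_0\asymp m\log m$ dominates the $\alpha$-entry.

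*The variables $\omega$.* The mode $n=1$ consists of rotations. The off-diagonal entries are $-4\pi a^2\Gamma^3+O(a^2\Gamma)$. Subtracting the symbol at $n=1$, which vanishes, we find that the symbol at $n$ is
$$4\pi a^2(T_n-T_1)+O\big(a^2m\log(2+n)\big).$$
For fixed $n$, $T_n=\frac12n^2A_0+O(m)$. For $n\to\infty$, $T_n\gtrsim mn^2\Lambda_n\gg T_1$. So for $n\ne1$ the symbol has modulus $\gtrsim a^2m(1+n^2)$.

On mode $n$ we have $|P|^2\asymp m(|\alpha|^2+(1+n^2)|Y|^2)$. The lemma follows. ∎

**Proposition 4.** For $k\ge1$ and $|P|\le s_0/2$ we have $D^kF_0\preceq r$. The restriction $F_0|_{\mathcal P}$ has a critical point $P^*$ with $|P^*|\preceq r^{3/5}$. Its Hessian there has an inverse of norm $\preceq1/r$.

*Proof.* By (3), the Coulomb sum has second derivatives $\preceq r$. Also $\|w_P-w_0\|_2^2\lesssim1/m$. To see this, estimate $w_P$ and $w_0$ separately within distance $Cm^{-1/2}$ of the circle, and use the bound on $\dot w$ elsewhere. Finally $v_0(x_j)-v_0(p_j)\preceq r$, by (3) and the $C^{1,\beta}$ bounds.

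Taylor expansion of $\mathcal N$ in $w$, together with $D\mathcal E(0)=0$, now gives $\mathcal E(P)-\mathcal E(0)\preceq r$. The first assertion follows from (9), Lemma 1(d) and (I).

Next, the derivatives of $\mathcal E$ of orders $1$ to $5$ along unit-speed lines are bounded. For the Coulomb sum this follows from (3). For $\mathcal N$, pull back the Lagrangian of (4) by the maps $\psi_t$ from the proof of Lemma 1(d). We have:

- $|\partial_t^k(w\circ\psi_t)|\lesssim w$;
- $w\lesssim1+|v|$ on the support of $\Theta(w-v)$;
- $|\Theta^{(k)}(w-v)|\lesssim(1+|v|)^{6-k}$ for $k\le6$.

So the Lagrangian is a uniformly $C^5$ function of $(t,v,\ell)\in\mathbb R\times H^1\times\mathbb R^4$, with uniformly invertible Hessian in $(v,\ell)$. Its critical value is uniformly $C^5$.

Interpolating between (9) and these $C^5$ bounds gives $DF_0(0)\preceq r^{8/5}$ and $D^2F_0(0)-D^2\mathcal E(0)\preceq r^{6/5}$. Lemma 3 and the implicit function theorem finish the proof. ∎

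**Corollary 5.** There is a nondegenerate solution $Q$ on $\mathbb R^3$ whose zero set contains a closed surface $\mathcal Z$ on which $\nabla Q\ne0$.

*Proof.* The slice $\mathcal P$ is transversal to the nine-dimensional Möbius orbits of configurations. By Lemma 1(c), $P^*$ gives a solution $Q$ whose kernel has dimension nine and is tangent to its orbit.

By (8) and Lemma 1(b), $\|Q-W_{P^*}\|\preceq r^{8/5}$. Dilate $2\pi Q/(am)$ about any $p_j$ by the factor $m/2\pi$. By (7) and elliptic regularity, the result converges in $C^1_{\rm loc}$, away from the poles, to
$$|X|^{-1}+\sum_{j\ne0}\big(|X-je_1|^{-1}-|j|^{-1}\big).$$
This function is periodic, and is positive on the axis by convexity. Off the axis its radial derivative is negative, and it tends to $-\infty$. So its zero set is a regular periodic tube. Fix one large $m$, and project stereographically from a point off the resulting torus. ∎

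From now on $Q$ is fixed, and $m\to\infty$ again.

## 4. Inserting crowns into an approximate solution

Suppose $u(y)\ne0$ and $R\in SO(3)$. Put $X^*=X/|X|^2$, $A=|u(y)|$, $b=\nabla u(y)/u(y)^3$, and
$$\gamma(X)=y+A^{-2}\big((RX)^*+b\big)^*.$$
Then $\gamma^*|u|=1+O(|X|^2)$. For a unit vector $e$, define
$$\mathsf E^0_u(y,e)=u^{-6}\big(3u_e^2-|\nabla u|^2-uu_{ee}\big),\qquad\mathsf E_u=\mathsf E_u^0-3\lambda u^{-4}.$$
The quantity $2\mathsf E^0_u$ is the Schouten tensor of $u^4dx^2$ evaluated on a unit vector, so it is Möbius invariant. In particular $\mathsf E_u^0(y,Re_1)=-\partial_1^2(\gamma^*|u|)(0)$.

We consider families $u=u_\sigma\in H_0^1$ with a fixed number of marked points $y_i$ and free rotations $R_i$. The parameter $\sigma$ ranges over a fixed relatively compact open subset of a manifold. Put $\delta=r/A^2$. There are three regimes, up to constant factors.

| regime | $A$ | $\rho$ | $\delta$ | $\varepsilon$ | marked points |
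|---|---|---|---|---|---|
| (G) | $1$ | $1$ | $r$ | $r^2$ | one |
| (E) | $r^{3/10}$ | $1$ | $r^{2/5}$ | $r^{4/5}$ | one |
| (P) | $r^{3/8}$ | $r^{9/40}$ | $r^{1/4}$ | $r^{1/5}$ | several |

We assume the following.

**(B1)** $u=V+o(1)$ for a configuration $(z,Q_l)$ with a fixed number of bubbles, satisfying (H). It is tame in $\sigma$, with the $y_i$ counted as centres. The map $\sigma\mapsto(z,Q_l,y_i,R_i)$ is a submersion. Moreover $|y_i-y_{i'}|\gtrsim1$ for $i\ne i'$, $|y_i-x_l|\gtrsim\rho$, $\mu_l\lesssim\rho^2$, and $|u|\lesssim\rho+\sum_{l\ge1}\hat U_l$.

**(B2)** On $B(y_i,c\rho)$, $|u|\asymp A$ and $|\nabla^ju|\lesssim A\rho^{-j}$. The quantities $\log|u(y_i)|$ and $\rho\nabla\log|u|(y_i)$ have bounded $\sigma$-derivatives.

**(B3)** The mismatch $k=\gamma^*|u|-U$ satisfies $|\nabla^jk|\lesssim\varepsilon^{j/2}r^{-j}$ for $j=2,3$ and $|X|\lesssim r$.

**(B4)** $J'(u)=c+f$, with $c\in E_0$ and $c=c^0+o(1)$. In (G), $f=0$ and $\mathcal C(u)=0$. In (E) and (P), $\|f\|_{6/5}+|\mathcal C(u)|\lesssim r^{7/10}\varepsilon$, and $|f|\lesssim A^5$ on $B(y_i,c\rho)$.

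**Proposition 6.** There is a smooth function $\mathcal F(\sigma)$ whose critical points give sign-changing solutions of (1) with energy $\gtrsim m$. It depends on $R_i$ only through $e_i=R_ie_1$, and all its derivatives are $\preceq1$. With $K_m=4\pi\zeta(3)r^3$,
$$\mathcal F=\mathrm{const}+J(u)+K_m\sum_i\mathsf E_u(y_i,e_i)+\tilde O(r^{11/10}\varepsilon). \tag{11}$$

*Proof.* We describe one marked point $y$, with $u(y)>0$. If $u(y)<0$, change all signs. Each marked point has its own parameter $P\in\mathcal P$, and $s$ denotes the largest of their norms.

**Step 1: the inserted function.** Project $S^3$ stereographically from $x_0=p_0$, with the circle going to the $X_1$-axis. Scale so that $U_0$ becomes $U$. The constant $1$ becomes $(2\mu_*/(\mu_*^2+|X|^2))^{1/2}$, where $\mu_*=\frac12a_0^2(1+O(a^4))$. The distance to $p_0$ is $d=2\mu_*(\mu_*^2+|X|^2)^{-1/2}$.

Then map to $\mathbb R^3$ by $\gamma$. We use the same letters for corresponding functions in the three pictures. Thus $U_0=\gamma_*U$ agrees with $u$ to first order at $y$.

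Put $D=W-U_0$, and let $B$ be the region $d\ge\pi/m$. This is a ball $|X|\lesssim r$, and a ball of radius $\asymp\delta$ around $y$ in $\Omega$.

Let $\eta=s+m^{-3/2}+\delta^2/\rho^2$. We have $\gamma_*|X|^{-1}=A^{-1}|x-y|^{-1}$ and $r/|X|\lesssim\delta/|x-y|+\delta/\rho$. So (7) gives
$$|D(x)|\preceq\frac{A\delta}{|x-y|}\Big(\eta+\frac{\delta^2}{|x-y|^2}\Big)\quad\text{outside }B. \tag{12}$$
On the cap $d<\pi/m$, the functions $LD$, $\ell$, $v_*$ and $\sum_{j\ne0}U_j$ are bounded. So outside $B$, $\Delta D$ and $\ell$ are $\tilde O(r^{5/2})$ in $L^{6/5}$, and $v_*+\sum_{j\ne0}U_j$ is $\tilde O(r^{1/2})$ in $L^6$.

On $B\subset S^3$ we have $|W|^k+U_0^k\lesssim\Xi_k:=1+\sum_{j\ne0}U_j^k$. Using $U_0\lesssim a/d$ and summing over $j$,
$$\|\Xi_4U_0\|_{L^{6/5}(B)}+\int_B\Xi_5U_0\preceq r,\qquad\int_B\Xi_4U_0^2\preceq r^2. \tag{13}$$
In $\Omega$, $|D|$ is bounded by a sum of Coulomb potentials of total charge $\preceq A\delta$. With (13), this gives
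$$\|D\|_{L^2(B)}\preceq A\delta^{3/2},\qquad\|\Delta D\|_{L^1(B)}\preceq A\delta. \tag{14}$$

**Step 2: Lemma 1 applies.** Add the $m$ bubbles $-v_*$ and $U_j$, $j\ne0$, to the background configuration.

*Hypothesis (H).* The new bubbles satisfy (H) among themselves. Their sum is small in $L^6$ outside $B$. On $B$ all other envelopes are bounded, while the first and fifth powers of this sum have integral $o(1)$ by (13). So (H) holds.

*Tameness in $(\sigma,P)$.* Take the images of the $x_j$ as centres, and give $-v_*$ the centre of $U_{m/2}$. The inequalities $|\partial_t^k(x_i-x_j)|\lesssim|x_i-x_j|$ hold for all indices, including $0$. They are therefore preserved by inversion about $x_0$. Indeed, for points at comparable distances from $x_0$ one rescales to a unit annulus, and otherwise one uses the triangle inequality. By (B2), $\gamma|_B$ is, after rescaling, a uniformly smooth family of diffeomorphisms. Tameness follows from this and (B1).

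*The parameters submerse onto all configurations.* Fix the background. The centre and scale of the image of $v_*$ are
$$y+\frac{A^{-2}\mu_*^2b}{1+\mu_*^2|b|^2},\qquad\frac{A^{-2}\mu_*}{1+\mu_*^2|b|^2}.$$
By (B2) and $\mu_*\ll A^2\rho$, this is a local diffeomorphism of $(y,\alpha_0)$. For fixed $(y,\alpha_0)$, the other coordinates of $P$ move the remaining bubbles freely, except for $\omega_{m/4}$. Those two directions are supplied by $R$.

So critical points of $F(\sigma,P)$ give solutions. In the frame of each bubble they converge weakly to that bubble, so they change sign. Their energy is $\gtrsim m$, and they are classical by elliptic regularity.

**Step 3: the residual.** Call a quantity *negligible* if it is
$$\preceq r^{11/10}\varepsilon+r\varepsilon s+r\delta s^2.$$
By the table, $r^{10/3}$, $r\delta^4$, $r\varepsilon^{3/2}$ and $(A\delta\eta)^2=r\delta\eta^2$ are negligible. In (P), so are $r\delta\eta$ and $r\delta^2$.

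Take $\tilde V=u+\chi\sum_iD_i$, with multipliers $c$ and $-\ell_i$. On $B$ we have $|\tilde V-W|\preceq\varepsilon U_0$, by (B3) and (12). Apart from the terms in (8) and (B4), the residual consists of the following.

- The nonlinear mismatch on $B$. It is $\preceq r\varepsilon$ by (13).
- The term $\lambda\chi D$, the cutoff commutator, and $\tilde V^5-u^5$ outside the balls. These are $\preceq A\delta\eta+A\delta^{5/2}$ by (12), (14) and $\|u^4\|_{6/5}\lesssim\rho$.
- The terms $\Delta D$ and $\ell$ outside $B$. They are $\preceq r^{5/2}$.
- The change in the background constraints. It is $\preceq A\delta\eta+A\delta^{5/2}$, by (12), (14) and $\mu_l\lesssim\rho^2$.
- The change in the new constraints. It is $\preceq r\varepsilon+r^{7/3}$. Here we use (13) on $B$, and Hölder's inequality with $\|\tilde V-W\|_6\lesssim m^{1/6}$ outside.

The square of the residual is therefore negligible. By (5), so are the terms of $\mathcal J$ containing $\ell$. Lemma 1(b) shows that, up to negligible terms,
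$$F=J(\tilde V)-\int c\,\chi\sum D_i,\qquad F_0=J_0(W).$$

**Step 4: the energy.** Put $\mathcal R=F-J(u)-\sum_i(F_0(P_i)-J_0(U))$ and $N(u,D)=\frac16((u+D)^6-u^6-6u^5D)$.

Interactions between different $D_i$ occur only in (P). By (12)–(14) they are $\preceq r\delta\eta+r^{7/3}$, hence negligible. Each marked point contributes
$$\int f\chi D+\tfrac12\big(\|\chi D\|^2-\|D\|^2\big)-\frac\lambda2\int\chi^2D^2-\int\big(N(u,\chi D)-N(U_0,D)\big). \tag{15}$$

The first term vanishes in (G). Otherwise it is $\preceq r^3+r^{6/5}\varepsilon$, which is negligible. The second term equals $\frac12\int(|\nabla\chi|^2D^2+(1-\chi^2)D\Delta D)$, which is negligible by Step 1.

By (12) and $\int u^4\lesssim\rho^2$, the part of the last integral outside $B$ is $\preceq r\delta\eta^2+r^3$. This is negligible in (E) and (P). In (G), the bound $|u-U_0|\lesssim|x-y|$ near $y$ improves $r^3$ to $r^4$, so it is negligible there too.

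By (13), the part on $B$ equals
$$\int_Bk\,(W^5-U_0^5-5U_0^4D)+\tilde O(r^2\varepsilon^2), \tag{16}$$
which is $\preceq r\varepsilon$. Finally, $\int\chi^2D^2\preceq r\delta^2+r\delta\eta^2$. Altogether
$$\mathcal R\preceq r\varepsilon+r\delta s^2. \tag{17}$$

Now let $P=0$. In the $X$-picture, $a/|\cdot-p_j|$ becomes $\mathsf q_j/|X-X_j|$, where for $0<|j|\le m/2$
$$X_j=\frac rj\big(1+O(j^2/m^2)\big)e_1,\qquad \mathsf q_j=\frac r{|j|}\big(1+O(j^2/m^2)\big).$$
On $S^3$, the bracket in (16) is $\sum_{j\ne0}U_j^5+O(\Xi_4)$, and $|k|\lesssim\varepsilon U_0(md)^{-2}$. The $O(\Xi_4)$ term contributes $\tilde O(r^2\varepsilon)$. Taylor expansion of $k$, using (B3), shows that (16) equals
$$2\pi\,\partial_1^2k(0)\sum\mathsf q_j|X_j|^2+\tilde O(r\varepsilon^{3/2}+r^2\varepsilon)=K_m\big(\tfrac13-\mathsf E_u^0\big)+\text{negligible}.$$

The $\lambda$-term is negligible in (P). For (G) and (E), put
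$$D_\infty=\sum_{j\ne0}|j|^{-1}\big(|X-e_1/j|^{-1}-|X|^{-1}\big).$$
Since $\big\||X-X'|^{-1}-|X|^{-1}\big\|_2^2=4\pi|X'|$, Euler's identity $\zeta(2,1)=\zeta(3)$ gives
$$\int D_\infty^2=8\pi\sum_{i,j\ge1}\frac1{ij\max(i,j)}=24\pi\zeta(3).$$
By (6), $(2\mu_*)^{1/2}v(p_0)=\sum\mathsf q_j$. Also $v=v(p_0)+O(d)$. Comparing term by term, $D-D_\infty(\cdot/r)=\tilde O(r^2)$ in $L^2(|X|\le1)$.

The region $|X|>r^{9/10}$ is negligible by (12). On its complement, $|\gamma'|=A^{-2}(1+O(r^{3/10}))$. Hence $\frac\lambda2\int\chi^2D^2=3\lambda K_mA^{-4}$ up to negligible terms. We conclude that
$$\mathcal R|_{P=0}=\mathrm{const}+K_m\sum\mathsf E_u(y_i,e_i)+\tilde O(r^{11/10}\varepsilon). \tag{18}$$

**Step 5: eliminating $P$.** By (17), Lemma 1(d) and (I), all $P$-derivatives of $\mathcal R$ are $\preceq r(\varepsilon+\delta)$. Apply Taylor's formula with step $\min(s_0/2,\sqrt{\varepsilon/\delta})$ and use (17). This gives $D_P\mathcal R(0)\preceq r\beta$, where
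$$\beta=\varepsilon+\sqrt{\varepsilon\delta}\asymp r^{3/2},\ r^{3/5},\ r^{1/5}\quad\text{in (G), (E), (P) respectively}.$$
The same bound holds on the segment from $0$ to $P^*$.

By Proposition 4, $F(\sigma,\cdot)$ has a locally unique critical point $P_\sigma=P^*+\tilde O(\beta)$. Let $\mathcal F$ be its value. Then
$$\mathcal F=\mathrm{const}+J(u)+\mathcal R|_{P=0}+\tilde O\big(r\beta(\beta+r^{3/5})\big).$$
In each regime $\beta(\beta+r^{3/5})\lesssim r^{1/10}\varepsilon$. So (11) follows from (18).

By (I), all derivatives of $r^{-1}D_PF$ in $(\sigma,P)$ are $\preceq1$. Hence so are those of $P_\sigma$ and of $\mathcal F$. Rotations about the $X_1$-axis preserve $\mathcal P$, so uniqueness shows that $\mathcal F$ depends only on $R_ie_1$. ∎

## 5. The range $\lambda_*<\lambda\le\lambda_1$

Let $E=\ker(\Delta+\lambda)\subset H_0^1$, possibly zero. Define the Dirichlet Green function by
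$$(-\Delta-\lambda)G(\cdot,x)=4\pi(\delta_x-\Pi_E\delta_x),\qquad G(\cdot,x)\perp E.$$
It differs from the Green function for $\lambda=0$ by a bounded function. Moreover
$$G(x,y)=\frac{\cos(\sqrt\lambda|x-y|)}{|x-y|}-H(x,y),$$
with $H$ smooth in $\Omega\times\Omega$. The Robin function $g(x)=H(x,x)$ tends to $+\infty$ at $\partial\Omega$.

We use the following classical fact [1, 2, 7]. If $\lambda<\lambda_1$ and $\min g<0$, then the infimum $c_1$ of $J$ on the Nehari manifold $\{u\ne0:J'(u)u=0\}$ is less than $J_0(U)$. The positive minimizers then form a nonempty compact set $\mathcal G$ of solutions. This is the range $\lambda_*<\lambda<\lambda_1$.

Let $d=\operatorname{dist}(y,\partial\Omega)$. Give $\Omega\times S^2$ a complete metric equal to $d^{-2}dy^2+de^2$ near $\partial\Omega$.

**Lemma 7.** Let $u$ range over a compact family of smooth positive functions that vanish on $\partial\Omega$ with nonzero normal derivative. There are $d_0,T>0$ with the following properties.

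(a) $|\nabla_{y,e}\mathsf E_u|\ge1$ where $d<d_0$.

(b) For any continuous map $S^2\to\{(u,y,e):\mathsf E_u(y,e)<-T\}$, the component $e$ has degree $0$.

*Proof.* Let $\nu=\nabla d$. The function $d^6\mathsf E_u$ is smooth up to the boundary, where it equals $|\nabla u|^{-4}(3(e\cdot\nu)^2-1)$. This expression and its $e$-gradient never vanish together, which gives (a).

For large $T$, the inequality $\mathsf E_u<-T$ forces $d$ to be small and $e\ne\pm\nu$. Then $e$ is homotopic both to $\nu$ and to $-\nu$, whose degrees are opposite. ∎

**The case $\lambda<\lambda_1$, $\min g<0$.** Let $E_0$ contain all eigenfunctions with eigenvalue at most $\lambda+1+5\max_{\mathcal G}\|u\|_\infty^4$. For $z$ near $\Pi_0\mathcal G$, the implicit function theorem gives a unique smooth family $u_z>0$ extending $\mathcal G$, with $\Pi_0u_z=z$ and $J'(u_z)\in E_0$.

Put $j(z)=J(u_z)$. Then $j'(z)z=J'(u_z)u_z$. On $\Pi_0\mathcal G$ we have $j''(z)[z,z]\le J''(u_z)[u_z,u_z]<0$, because $J''>0$ on $E_0^\perp$. So near $\Pi_0\mathcal G$, the set $\{j'(z)z=0\}$ is a hypersurface transversal to rays. Let $\mathcal M$ be a small compact neighbourhood of $\Pi_0\mathcal G$ in it. On $\mathcal M$ we have $j\ge c_1$, with equality only on $\Pi_0\mathcal G$.

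The family $u_z$, with $y$ in any fixed compact set, satisfies (B1)–(B4) in regime (G). Apply Proposition 6 and (I), and eliminate the radial variable of $z$. Up to a constant, we obtain
$$j(z)+K_m\big(\mathsf E_{u_z}(y,e)+o(1)\big)\quad\text{in }C^1,\qquad z\in\mathcal M,\ d\ge d_0/2.$$
Extend this function to $\mathcal M\times\Omega\times S^2$ by cutting off the $o(1)$ term in $d_0/2<d<d_0$.

Take the minimax over maps from $S^2$ whose $e$-component has degree one. By Lemma 7(b), the level is $c_1+O(K_m)$. Near this level, a point with $z$ near $\partial\mathcal M$ must have $d<d_0$. Where $d<d_0$, we deform in $(y,e)$ only, using Lemma 7(a). The deformation argument gives a critical point with $d\ge d_0$ and $z$ in the interior of $\mathcal M$. It corresponds to a critical point of $\mathcal F$.

**The case $\lambda=\lambda_1$.** Take $E_0=\mathbb R\phi_1$ and $u=z=r^{3/10}t\phi_1$ with $t>0$. This satisfies (B1)–(B4) in regime (E). By (11) and (I),
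$$r^{-9/5}(\mathcal F-\mathrm{const})\to-\frac{t^6}6\int\phi_1^6+4\pi\zeta(3)\,t^{-4}\,\mathsf E_{\phi_1}(y,e)\quad\text{in }C^\infty_{\rm loc}.$$
Where $\mathsf E_{\phi_1}<0$, the limit has a nondegenerate maximum in $t$, with value $-C|\mathsf E_{\phi_1}|^{3/5}$. Eliminate $t$ and compose with a monotone function. This gives $\mathsf E_{\phi_1}+o(1)$ in $C^1$ on compact subsets of $\{\mathsf E_{\phi_1}<0\}$.

At a maximum point of $\phi_1$ we have $-\partial_e^2\phi_1\le\lambda\phi_1$, so $\mathsf E_{\phi_1}<0$ there for all $e$. By Lemma 7(b), the above minimax level for $\mathsf E_{\phi_1}$ is therefore some $c_*\in(-\infty,0)$. By Lemma 7(a), the critical set at level $c_*$ is compact. Cut off the $o(1)$ term outside a compact neighbourhood of this set. The minimax for the perturbed function gives critical points converging to this set, hence critical points of $\mathcal F$.

## 6. Point charges

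Let $\kappa=r^{1/40}$, $\mu=\kappa^{24}$, $\rho=\kappa^9$ and $E_0=E$. Fix $n$. The parameters are $t\in E$ and, for $1\le i\le n$,
$$x_i\in\Omega\ \text{(distinct)},\quad a_i\ne0,\quad\nu_i>0,\quad\xi_i\in\mathcal Z,\quad O_i,R_i\in SO(3),\quad Z_i\in\mathbb R^3\setminus\{0\}.$$
The letters $a_i,x_i$ no longer refer to §3.

Let $\tilde\xi_i$ be the point near $\xi_i$, on the normal line to $\mathcal Z$, with $(\mu\nu_i)^{1/2}Q(\tilde\xi_i)=\mu a_i$. Put
$$Q_i(x)=\frac{(\mu\nu_i)^{1/2}}{|x-x_i|}\,Q\big(\tilde\xi_i+\mu\nu_iO_i(x-x_i)^*\big),\qquad u=\frac1{4\pi}\int_\Omega G(\cdot,x)\sum Q_i^5\,dx+\mu t .$$
The marked points are $y_i=x_i+\rho Z_i^*$, and $u_z=z=\mu t$. The variables $(x_i,\nu_i,\tilde\xi_i,O_i)$ are local coordinates on the Möbius group. This gives the submersion in (B1).

Define $M_{ii}=g(x_i)$ and $M_{ij}=-G(x_i,x_j)$ for $i\ne j$. Also put
$$c_i=t(x_i)-(Ma)_i,\qquad p_i=\nu_i^{3/2}O_i^T\nabla Q(\xi_i),\qquad C(\xi)=\int\frac{Q(\xi+Z)^2}{|Z|^4}\,dZ>0.$$

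**The background.** We have $\int Q_i^5=4\pi\mu a_i$ and $\int|Q_i|^5|x-x_i|\lesssim\mu^{3/2}$. The kernel $|x-y|^{-1}-G(x,y)$ is locally Lipschitz in $x$, uniformly in $y$. Hence $|u-\sum Q_i|\lesssim\mu$ on $\Omega$, and near $x_i$
$$u-Q_i=\mu c_i+O\big(\mu|x-x_i|+\mu^{3/2}\big).$$
This gives (B1). It also gives (B4), with $c=-\Pi_E\sum Q_i^5$ and $f=\sum Q_i^5-u^5$, since $\|f\|_{6/5}+|\mathcal C(u)|\lesssim\mu^{3/2}=r^{9/10}$.

Let $\iota(Z)=x_i+\rho Z^*$. Taylor expansion of $Q$ gives, on compact subsets of $\{Z\ne0\}$,
$$\iota^*u=\kappa^{39/2}\Big(a_i+\kappa^3p_i\cdot Z+\kappa^9\frac{c_i}{|Z|}+O(\kappa^{15})\Big). \tag{19}$$
This can be differentiated in $Z$, by interior elliptic estimates. It can be differentiated in the parameters, because the parameter derivatives of $Q_i^5(x_i+\cdot)$ obey the same two moment bounds. Thus (B2) holds.

In the $Z$-chart, the ball $B$ has radius $\asymp\kappa$. After rescaling it to unit size, the $j$-th derivatives of $\log|\iota^*u|$ are $O(\kappa^{4j})$ for $1\le j\le3$. The normalizing map is then a similarity composed with a special conformal map with parameter $O(\kappa^4)$. It preserves these bounds. This is (B3), with $\varepsilon=\kappa^8$. So we are in regime (P).

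**The energy.** Expanding $u^6$ near each $x_i$,
$$J(u)=nJ_0(Q)-\frac12\sum\int Q_i^5\,(u-Q_i+\mu t)+O(\mu^3).$$
We have $|x-y|^{-1}-G=H+\frac\lambda2|x-y|+O(|x-y|^3)$. For an entire solution $q=O(|x|^{-2})$, the identity $\Delta^2|x|=-8\pi\delta_0$ gives $\iint|x-y|\,q^5(x)q^5(y)=-8\pi\int q^2$. Apply this to the profile of $Q_i$ with $\xi_i$ in place of $\tilde\xi_i$, a change of size $O(\mu^{1/2})$. We obtain
$$J(u)=nJ_0(Q)+\mu^2\Big[2\pi\Big(a^TMa-2\sum a_it(x_i)\Big)-\frac\lambda2\sum C(\xi_i)\nu_i^2\Big]+O(\mu^{5/2}). \tag{20}$$

From now on, measure $e_i$ in the $Z$-chart. By (19) and Möbius invariance, omitting the index $i$,
$$r^3\mathsf E_u=\mu^2\big(\mathsf F-\kappa^3\mathsf G+O(\kappa^6)\big),$$
$$\mathsf F=a^{-6}\big(3(p\cdot e)^2-|p|^2\big),\qquad\mathsf G=6\mathsf F\,\frac{p\cdot Z}a+a^{-5}c\,\partial_e^2|Z|^{-1}.$$
The error in (11) is $\tilde O(\mu^2\kappa^4)$. By (I), $\mu^{-2}(\mathcal F-\mathrm{const})$ equals the bracket in (20) plus $4\pi\zeta(3)\sum(\mathsf F_i-\kappa^3\mathsf G_i)$, up to $o(\kappa^3)$ in every $C^k$.

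**Eliminating $e_i$, $Z_i$ and $\nu_i$.** Assume $c_i\ne0$. The function $\mathsf F$ is independent of $Z$, and has a nondegenerate critical point at $e=p/|p|$. There
$$a^7\mathsf G=12|p|^2\,p\cdot Z+a^2c\,\partial_e^2|Z|^{-1}.$$
This has the critical point
$$Z=\operatorname{sgn}(c)\Big(\frac{a^2|c|}{2|p|^3}\Big)^{1/4}e.$$
It is nondegenerate, because $\mathsf G$ is harmonic and axisymmetric, with nonzero second derivative along the axis.

After dividing the $Z$-equation by $\kappa^3$, the limiting Jacobian in $(e,Z)$ is triangular and invertible. So we eliminate $(e_i,Z_i)$. The dependence of the limit on $\nu_i$ is then
$$8\pi\zeta(3)|\nabla Q(\xi_i)|^2a_i^{-6}\nu_i^3-\tfrac\lambda2C(\xi_i)\nu_i^2 .$$
Since $\lambda>0$, this has a nondegenerate minimum at a positive $\nu_i$. Its value is $-2\pi\beta(\xi_i)a_i^{12}$, where $\beta$ is a smooth positive function on $\mathcal Z$. We have proved the following.

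**Proposition 8.** On compact sets where $a_i\ne0$, $c_i\ne0$ and the $x_i$ are distinct, there are functions of $(a,x,\xi,t,O)$ that converge in $C^\infty$ to
$$\Psi=a^TM(x)a-2\sum a_it(x_i)-\sum\beta(\xi_i)a_i^{12}.$$
Their critical points give sign-changing solutions of (1) with energy $\gtrsim m$.

Where $\partial_{a_i}\Psi=0$, we have $c_i=-6\beta a_i^{11}\ne0$. So the restriction on $c_i$ is harmless.

It now suffices to eliminate some further variables and arrive at a compact set of local maxima, or of local minima, that is strict as a set. Such a set yields a critical point of every nearby function.

## 7. Equilibria of the charges

### 7.1 The case $\lambda<\lambda_1$, $g\ge0$

This is the range $0<\lambda\le\lambda_*$. Here $E=0$ and $G>0$. Take $n=2$, $a_1=\sqrt{s_1}$ and $a_2=-\sqrt{s_2}$. Then
$$\Psi=g(x_1)s_1+g(x_2)s_2+2G(x_1,x_2)\sqrt{s_1s_2}-\beta(\xi_1)s_1^6-\beta(\xi_2)s_2^6 .$$
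The Hessian in $(s_1,s_2)$ is negative definite. The maximum is positive. It is attained with $s_1,s_2>0$, because the square root has infinite slope at $0$. Eliminate $(s_1,s_2)$.

The maximum value tends to $+\infty$ when either point approaches $\partial\Omega$, or when the two points approach each other. So it has a nonempty compact set of global minima in $(x,\xi,O)$. This settles the case.

### 7.2 The case $\lambda>\lambda_1$

Let $\beta_0=\min\beta$ and $\Psi_0=a^TMa-\beta_0\sum a_i^{12}$. Let $K=\{\phi_1\ge h\}$, with $h>0$ small. We maximize $\Psi_0$ over
$$a_i\ge0,\qquad x_i\in K,\qquad\sum a_i\phi(x_i)=0\quad\text{for all }\phi\in E. \tag{21}$$
Terms with $a_i=0$ are omitted. The function is upper semicontinuous, and tends to $-\infty$ as $|a|\to\infty$. So the maximizers form a nonempty compact set.

**Lemma 9.** For small $h$ and large $n$, every maximizer has all $a_i>0$ and has distinct points $x_i$ in the interior of $K$. The constraints in (21) are independent there.

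*Proof.* We consider an arbitrary sequence of maximizers with $n\to\infty$, and pass to subsequences freely. Put $S=\sum a_i$.

*Size.* For small $h$ there is a small $\psi\in E$ such that $\varrho=(\phi_1-\psi)1_K$ is positive on $K$ and orthogonal to $E$. Since $\iint G\phi_1\phi_1<0$, we may also assume $\iint G\varrho\varrho<0$.

Approximate the normalized measure $\varrho\,dx$ by $n$ points, with convergence of the discrete energy; an independent random sample does this almost surely. Restore (21) using weights $1+\psi_n(x_i)$, where $\psi_n\in E$ and $\psi_n\to0$. This shows $\max\Psi_0\gtrsim n^2$.

On $K$ we have $G\ge|x-y|^{-1}-C$. Hence $S\to\infty$ and
$$\sum_{i\ne j}\frac{a_ia_j}{|x_i-x_j|}+\sum a_i^{12}\lesssim S^2. \tag{22}$$
In particular $\max a_i=o(S)$, and $S^{-1}\sum a_i\delta_{x_i}$ converges to a probability measure $\varpi$ of finite Newtonian energy.

*The constraints.* Consider variations $a_i\mapsto a_i(1+\psi(x_i))$ and $x_i\mapsto\exp(X)(x_i)$. Here $\psi$ is a smooth function and $X$ is a smooth vector field tangent to $\partial K$. The derivative of the constraints, divided by $S$, tends to
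$$\phi\mapsto\int(\psi\phi+X\cdot\nabla\phi)\,d\varpi.$$
These functionals span $E^*$. Otherwise, for some nonzero $\phi\in E$, the measure $\varpi$ is carried by
$$\{\phi=0,\ \nabla\phi=0\}\cup\big(\{\phi=0\}\cap\partial K\big).$$
Both are real analytic sets of dimension at most one. For the first, this follows from uniqueness for the Cauchy problem. For the second, $\phi$ cannot vanish on a component of $\partial K$, because the adjacent thin collar has first eigenvalue greater than $\lambda$. Such sets have zero capacity, a contradiction.

So we can fix a family of these variations, with parameter $\theta\in\mathbb R^{\dim E}$, that corrects a constraint error of size $\mathsf e=o(S)$ using $|\theta|\lesssim\mathsf e/S$. In particular, the constraints are independent.

By (22), the first two $\theta$-derivatives of $\Psi_0$ are $O(S^2)$. So the Lagrange multiplier $t\in E$ is $O(S)$. The function $\tilde\Psi=\Psi_0-2\sum a_it(x_i)$ is stationary in $\theta$ and in every positive $a_j$.

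*Moving one charge.* The terms of $\tilde\Psi$ involving the $j$-th charge are
$$2a_jV_j(x_j)+g(x_j)a_j^2-\beta_0a_j^{12},\qquad V_j=-\sum_{i\ne j}a_iG(\cdot,x_i)-t .$$
Since $\phi_1\perp E$,
$$\int V_j\phi_1=\frac{4\pi}{\lambda-\lambda_1}\sum_{i\ne j}a_i\phi_1(x_i).$$
Hence $\sup V_j\gtrsim S$.

By (21), $-\Delta V_j\le\lambda V_j+O(a_j)$. The maximum principle gives $V_j\le C_0\phi_1\sup V_j$ for large $n$, with $C_0$ independent of $h$. Take $h<1/(2C_0)$. Then $V_j\le\frac12\sup V_j$ outside the interior of $K$, and $\sup V_j$ is attained at an interior point $x'$.

On $K$ we have $V_j\le CS-\sum_{i\ne j}a_i/|\cdot-x_i|$. So the last sum is $O(S)$ at $x'$. If $a_j>0$, stationarity gives $V_j(x_j)+g(x_j)a_j=6\beta_0a_j^{11}$. The sum is then also $O(S)$ at $x_j$, and $a_j^{11}=O(S)$.

Replace $(a_j,x_j)$ by $(a',x')$, where $a'=a_j$ if $a_j>0$, and $a'>0$ is small otherwise. By the preceding bounds, the first $\theta$-derivative of $\tilde\Psi$ changes from $0$ to $O(a'S)$. The second remains $O(S^2)$. Restoring (21) needs $|\theta|\lesssim a'/S$, and so costs $O(a'^2)$.

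If $a_j=0$ or $x_j\in\partial K$, the net gain is at least $a'\sup V_j-O(a'^2)>0$. This contradicts maximality. Finally, the points are distinct by (22). ∎

Fix such an $n$. Near the set of maximizers, take a tubular neighbourhood of the constraint manifold, with normal coordinate $\omega=\Pi_E\sum a_i\delta_{x_i}$. Then $\Psi=\Psi|_{t=0}-2\langle t,\omega\rangle$ has a nondegenerate critical point in $(\omega,t)$, at $\omega=0$. Eliminate these variables; there are none if $E=0$.

What remains is $\Psi|_{t=0}$ on the constraint manifold. It has a compact strict local maximum set, given by the maximizers of Lemma 9 together with $\beta(\xi_i)=\beta_0$ and arbitrary $O_i$. Proposition 8 gives a solution for every large $m$.

Sections 5, 7.1 and 7.2 cover all $\lambda>0$. In each case, for every large $m\in4\mathbb N$, we obtain a sign-changing solution with energy $\gtrsim m$. This proves the Theorem. ∎
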